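\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{setting}{Setting}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Crystallization of one-dimensional Riesz gases]{Concentration inequalities for ordered particles with applications to the crystallization of Riesz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the fluctuations of ordered particles with a convex pair interaction by the resistance of a random electrical network, adapting a method of Magazinov and Peled for random surfaces.

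The bounds determine when the one-dimensional Riesz gas, with pair potential $\sgn(s)|x|^{-s}$, $s>-1$, breaks translation symmetry. The classical gas and the gas of fermions are crystals at \emph{every} positive temperature if $s<0$, and at no positive temperature if $s\ge0$. This answers a question in Lewin's survey (2022) and shows that the symmetry is not restored at the melting temperature proposed by Lelotte (2023). The fermionic ground state is a crystal, for every strength of the interaction, exactly when $s<1$. For the Coulomb repulsion $1/|x|$, its number variance in an interval of length $L$ is asymptotic to an explicit multiple of $\sqrt{\log L}$, as in the theory of Schulz (1993).
\end{abstract}
\maketitle

\section{Introduction}

This paper has two parts. The first gives variance bounds for log-concave systems of ordered particles which are not uniformly log-concave. The second uses them to decide for which exponents and temperatures the one-dimensional Riesz gas is a crystal.

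\subsection{Concentration inequalities for ordered particles}\label{sec:intro-conc}

Let $X$ be a random vector with density $e^{-f}$ on an affine subspace $E\subseteq\R^N$, where $f:E\to(-\infty,\infty]$ is convex. The Hessian of $f$ exists almost everywhere on $\{f<\infty\}$. For $\eta\in\R^N$, let $R_\eta(x)$ be the infimum of the numbers $R$ such that
\[
\langle\eta,\chi\rangle^2\le R\,\langle\chi,(\Hess f)(x)\chi\rangle\qquad\text{for all $\chi$ parallel to $E$}.
\]
When the Hessian is the Laplacian of a weighted graph, $R_\eta$ is an effective resistance. The Brascamp--Lieb inequality~\cite{BL76} reads
\begin{equation}\label{eq:BL}
\Var\langle\eta,X\rangle\le\E R_\eta(X).
\end{equation}
Magazinov and Peled~\cite[Theorem 1.1]{MP22} proved that, with a universal constant $C$,
\begin{equation}\label{eq:MP}
\Var\langle\eta,X\rangle\le\frac{Ct}{\P(R_\eta(X)\le t)^3}\qquad\text{for all }t>0.
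\end{equation}
They used this to localize random surfaces with degenerate convex potentials. Their point is that the conductances need no lower bound, provided that the network of a \emph{typical} configuration conducts well.

We apply this idea to particles on a line. The network is now a complete graph, and the conductance between two particles degenerates as they move apart. Write $\bar X_m:=\frac1m(X_1+\dots+X_m)$.

\begin{thm}[Concentration of block averages]\label{thm:block}
There is a universal constant $C$ with the following property. Let $X$ be as above, with $X_1<\dots<X_N$ almost surely. Let $J:(0,\infty)\to(0,\infty)$ be non-increasing, and suppose that almost surely
\begin{equation}\label{eq:hess}
\langle\chi,(\Hess f)(X)\chi\rangle\ge\sum_{i<j}J(X_j-X_i)(\chi_j-\chi_i)^2\qquad\text{for all $\chi$ parallel to $E$}.
\end{equation}
Then for $1\le m<n\le N$ and $\lambda>0$,
\[
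\Var(\bar X_n-\bar X_m)\le\frac{C\lambda^2}{\P(X_j-X_1\le\lambda j\text{ for all }j)^3}\int_{\lambda m}^\infty\frac{dr}{r^3J(r)}.
\]
\end{thm}

When the individual resistances have finite means, the following form of~\eqref{eq:BL} avoids the loss of a constant.

\begin{lem}[Mean resistances]\label{lem:mean}
Let $E$ be a linear subspace, spanned by finitely many vectors $b_e$. Let $r_e$ be positive functions with $\bar r_e:=\E r_e(X)<\infty$, and suppose that almost surely
\[
\langle\chi,(\Hess f)(X)\chi\rangle\ge\sum_e\frac{\langle b_e,\chi\rangle^2}{r_e(X)}\qquad\text{for all }\chi\in E.
\]
Then the covariance matrix of $X$ is at most that of the Gaussian vector in $E$ with density proportional to $\exp(-\frac12\sum_e\langle b_e,x\rangle^2/\bar r_e)$.
\end{lem}

\subsection{Crystallization of Riesz gases}

Let $w$ be an even function which is $C^2$ and convex on $(0,\infty)$, with $w'(r)\to0$ as $r\to\infty$. Our main example is the \emph{Riesz potential} with exponent $s>-1$,
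\[
w(r)=\sgn(s)|r|^{-s}\quad(s\ne0),\qquad w(r)=-\log|r|\quad(s=0).
\]
It satisfies $w''(r)=a|r|^{-2-s}$, where $a:=|s|(1+s)$ for $s\neq0$ and $a:=1$ for $s=0$.

We place an odd number $N\ge3$ of particles on the circle $\R/N\Z$, so that the density is one. Their energy is
\[
V(x):=\sum_{i<j}W(x_i-x_j),\qquad W(r):=w(r)+\sum_{m\ge1}\bigl[w(mN+r)+w(mN-r)-2w(mN)\bigr].
\]
Up to an additive constant, this is the usual periodic energy with a neutralizing background. The assumptions on $w$ imply that the series converges, that $W$ is even and $N$-periodic, and that $W-w$ is convex on $(0,N)$. We consider three laws for the positions.

\begin{setting}[Classical gas]\label{set:cl}
Here $0<\beta<\infty$, and the density is proportional to $e^{-\beta V}$.
\end{setting}
\begin{setting}[Fermions at positive temperature]\label{set:th}
Here $0<\beta<\infty$ and $\hbar>0$. The operator $H:=-\frac{\hbar^2}2\Delta+V$, defined as a form sum, acts on antisymmetric functions. The positions are measured in the state $e^{-\beta H}/\Tr e^{-\beta H}$.
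\end{setting}
\begin{setting}[Fermionic ground state]\label{set:gs}
Here $\beta=\infty$ and $\hbar>0$. The positions are measured in the ground state of $H$, which is unique by Lemma~\ref{lem:reduce}.
\end{setting}

For the Riesz potential, other densities and coupling constants reduce to these by scaling.

A \emph{thermodynamic limit} is a subsequential weak limit $P$, as $N\to\infty$, of the law of the periodically extended configuration $\cX\subset\R$, in the vague topology. Such limits exist and are translation invariant, so a broken symmetry must appear as a decomposition of $P$.

We call $P$ a \emph{crystal} if there is a measurable phase $\Theta(\cX)\in\R/\Z$, unaffected by changes to $\cX$ in bounded sets, such that almost surely
\[
\Theta(\cX+t)=\Theta(\cX)+t\qquad\text{for all }t\in\R.
\]
Conditioning on $\Theta$ then gives $P=\int_0^1P_\theta\,d\theta$, where the $P_\theta$ are mutually singular translates of a single state of period one. In the opposite direction, $P$ has \emph{no periodic order} if there are no $q\ne0$ and non-zero $\Psi\in L^2(P)$ satisfying $\Psi(\cX+t)=e^{iqt}\Psi(\cX)$ for all $t$.

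Two quantities from the harmonic approximation enter the results. The first is the phonon frequency $\omega(k)$ of the perfect lattice:
\begin{equation}\label{eq:omega}
\omega(k)^2:=2a\sum_{n\ge1}\frac{1-\cos nk}{n^{2+s}}\asymp
\begin{cases}|k|^{1+s}&s<1,\\ k^2\log(2\pi/|k|)&s=1,\\ k^2&s>1,\end{cases}
\qquad 0<|k|\le\pi.
\end{equation}
The second is the variance of an oscillator of frequency $\omega$. In Settings~\ref{set:cl}, \ref{set:th} and~\ref{set:gs} it is, respectively,
\[
\Phi(\omega):=\frac1{\beta\omega^2},\qquad\Phi(\omega):=\frac\hbar{2\omega}\coth\frac{\beta\hbar\omega}2,\qquad\Phi(\omega):=\frac\hbar{2\omega}.
\]
Put $s_c:=0$ if $\beta<\infty$ and $s_c:=1$ if $\beta=\infty$. Our main result is the following.

\begin{thm}[Phase diagram]\label{thm:main}
Let $s>-1$ and let $P$ be a thermodynamic limit of the Riesz gas in any of the three settings, with arbitrary values of the parameters.
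\begin{enumerate}
\item[(i)] If $s<s_c$ then $P$ is a crystal. The state $P_\theta$ is the law of $\{\theta+j+u_j:j\in\Z\}$, where $(u_j)$ is a stationary centered sequence with
\begin{equation}\label{eq:DW}
\E u_0^2\le v:=\frac1\pi\int_0^\pi\Phi\Bigl(\frac{\omega(k)}{\sqrt{\Gamma(3+s)}}\Bigr)dk<\infty.
\end{equation}
The number of particles in a bounded interval is almost surely determined by the configuration outside it. If $v<\frac1{12}$, then the one-particle density of $P_\theta$ is not constant.
\item[(ii)] If $s\ge s_c$ then $P$ has no periodic order.
\end{enumerate}
\end{thm}

The next theorem concerns the number $\cN(L)$ of particles in $(0,L]$.

\begin{thm}[Number variance]\label{thm:number}
In the situation of Theorem~\ref{thm:main}, $\Var\cN(L)$ is bounded if $s<s_c$. Otherwise, as $L\to\infty$, it is bounded above and below by constant multiples of
\[
\begin{array}{c|cccc}
&s=0&0<s<1&s=1&s>1\\\hline
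\beta<\infty&\log L&L^s&L/\log L&L\\
\beta=\infty&&&\sqrt{\log L}&\log L
\end{array}
\]
For the ground state with the Coulomb repulsion $w(r)=1/|r|$ and any $\hbar>0$,
\begin{equation}\label{eq:schulz}
\Var\cN(L)\sim\frac{\sqrt2\,\hbar}\pi\sqrt{\log L}.
\end{equation}
\end{thm}

In the classical setting, crystallization does not depend on the exact form of the potential.

\begin{thm}[General convex potentials]\label{thm:general}
Suppose that $w''\ge J$ on $(0,\infty)$, where $J$ is positive and non-increasing and
\begin{equation}\label{eq:dyson}
\int_1^\infty\frac{dr}{r^3J(r)}<\infty.
\end{equation}
Then, for every $\beta>0$, every thermodynamic limit of the classical gas is a crystal.
\end{thm}

An example is $w(r)=-\log^p(e^p+|r|)$ with $p>2$. Thus a potential which exceeds that of the log-gas only by a power of the logarithm already forces crystallization at all temperatures.

\subsection{Discussion and background}

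Few continuous particle systems are known to crystallize at positive temperature. The standard example is the one-dimensional Coulomb gas, $s=-1$. Its periodicity was established by Kunz~\cite{Ku74}, Brascamp--Lieb~\cite{BL75} and Aizenman--Martin~\cite{AM80}, and in the quantum case by Brascamp--Lieb~\cite{BL75} and Jansen--Jung~\cite{JJ14}. At that exponent the energy is an exactly quadratic function of the ordered positions. Dereudre and Digneaux~\cite{DD25} obtained a periodic phase and number rigidity for the classical gas with $-2<s\le-1$.

The behavior is different for $s\ge0$. For the log-gas, see Erbar--Huesmann--Lebl\'e~\cite{EHL21}. For $0<s<1$, Boursier~\cite{Bo21,Bo22} found the precise fluctuations of the classical gas and proved decay of correlations, and Dereudre--Vasseur~\cite{DV23} showed that number rigidity fails. Peilen and Serfaty~\cite{PS25} study fluctuations of Riesz gases in general dimension by transport methods.

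Lewin's survey~\cite{Lew22} raises the question of what happens for $-1<s<0$. On the basis of simulations, Lelotte~\cite{Lel23} proposed that the gas is then a solid at low temperature, a quasi-solid at intermediate temperature and a fluid at high temperature. To our knowledge, crystallization had not been proved for any $s\in(-1,0)$ at any positive temperature. Theorem~\ref{thm:main} proves it, and shows that the symmetry remains broken at all temperatures. Heuristically, the density modulation has size about $\exp(-2\pi^2\E u_0^2)$, which would make it very hard to detect in simulations at high temperature.

We also know of no earlier proof of crystallization in the quantum ground state for any $s\in(-1,1)$. At $s=1$, Schulz~\cite{Sc93} used bosonization to predict displacement fluctuations with variance of order $\sqrt{\log L}$, and hence density oscillations decaying like $\exp(-c\sqrt{\log L})$. Formula~\eqref{eq:schulz} and Lemma~\ref{lem:compare} prove the first of these predictions. For $s>1$, the logarithmic variance agrees with Haldane's harmonic fluid theory~\cite{Ha81}. We claim no novelty for the classical gas with $s\ge0$ or for the solvable ground state with $s=2$. They are included because the same proof covers them.

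The method has several sources besides~\cite{MP22}. Convexity in the ordered positions was exploited in~\cite{BL75}, and later in~\cite{BEY14,EHL21,Bo21,Bo22}. The construction of a phase from bounded fluctuations is due to Aizenman--Martin~\cite{AM80} and Aizenman--Goldstein--Lebowitz~\cite{AGL01}. Our lower bounds are versions of Mermin's inequality~\cite{Me68} and of the sum-rule bound of Mihara and Puff~\cite{MiPu68}. Condition~\eqref{eq:dyson} resembles Dyson's condition for long-range Ising chains~\cite{Dy69}.

The step which makes the method work at every temperature is simple. On the circle, particles whose labels differ by $n$ are at mean distance exactly $n$. This one fact controls the random network. The maximal ergodic inequality turns it into a bound on the typical resistance, as required by~\eqref{eq:MP}. For Riesz potentials, the log-concavity of marginals turns it into a bound on the mean resistances, so that~\eqref{eq:BL} suffices and gives explicit constants.

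The results have limitations. We use periodic boundary conditions, and we do not prove that the thermodynamic limit is unique. When $v\ge\frac1{12}$, we prove that the symmetry is broken but not that the one-particle density detects it. We do not prove Schulz's second prediction.

\subsection{Reader's guide}

Section~\ref{sec:conc} proves the inequalities of Section~\ref{sec:intro-conc}. Section~\ref{sec:prelim} rewrites the three settings as log-concave measures, bounds the Fourier modes of the displacement from above and bounds the structure factor from below. Section~\ref{sec:proofs} deduces the theorems. A reader interested only in classical crystallization needs the proof of Theorem~\ref{thm:block}, the first two paragraphs of Section~\ref{sec:coord}, Lemma~\ref{lem:criterion} and the proof of Theorem~\ref{thm:general}. From Section~\ref{sec:prelim} on, the constants $C,c>0$ may depend on $w$, $\beta$ and $\hbar$, but not on $N$.

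\section{Proofs of concentration inequalities}\label{sec:conc}

\subsection{One-dimensional log-concave distributions}

We call a distribution log-concave if it has a log-concave density on some affine subspace, possibly a point. This class is closed under affine maps, weak limits and conditioning on convex sets of positive probability~\cite{Bor74}. We need three standard facts.

\begin{prop}\label{prop:1d}
Let $\xi$ be a real log-concave random variable with variance $\sigma^2$, and let $p\ge1$.
\begin{enumerate}
\item[(a)] If $\sigma>0$, the density of $\xi$ is at most $C/\sigma$.
\item[(b)] $\E|\xi-\E\xi|^p\le C_p\sigma^p$.
\item[(c)] If $\xi\ge0$, then $\E\xi^p\le\Gamma(1+p)(\E\xi)^p$.
\end{enumerate}
\end{prop}

See~\cite[Proposition 2.1]{MP22} for (a), \cite{Bor74} for (b) and~\cite{KPB61} for (c).

\subsection{Proofs of the resistance bounds}

Both proofs use Thomson's principle in the following form. Suppose that $\langle\chi,(\Hess f)(x)\chi\rangle\ge\sum_e\langle b_e,\chi\rangle^2/r_e$ and that $\eta=\sum_e\vartheta_eb_e$. Then the Cauchy--Schwarz inequality gives
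\begin{equation}\label{eq:thomson}
R_\eta(x)\le\sum_e\vartheta_e^2r_e.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
Let $m_l:=\min(2^lm,n)$. In the sums below, $l$ runs over the integers $l\ge0$ with $m_l<n$. For every $\chi$,
\[
\langle\eta,\chi\rangle:=\bar\chi_n-\bar\chi_m=\sum_l(\bar\chi_{m_{l+1}}-\bar\chi_{m_l})=\sum_l\frac1{m_lm_{l+1}}\sum_{i\le m_l<j\le m_{l+1}}(\chi_j-\chi_i).
\]
Each pair $(i,j)$ occurs for at most one $l$, and at most $m_l^2$ pairs occur for a given $l$. On the event that $X_j-X_1\le\lambda j$ for all $j$, these pairs satisfy $X_j-X_i\le2\lambda m_l$. On this event, \eqref{eq:hess} and~\eqref{eq:thomson} give
\[
R_\eta(X)\le\sum_l\frac1{m_l^2J(2\lambda m_l)}\le11\lambda^2\sum_l\int_{2\lambda m_l}^{4\lambda m_l}\frac{dr}{r^3J(r)}\le11\lambda^2\int_{\lambda m}^\infty\frac{dr}{r^3J(r)}.
\]
Now apply~\eqref{eq:MP}, with $t$ equal to the right-hand side.
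\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mean}]
The Gaussian covariance is $A^{-1}$, where $A:=\sum_eb_eb_e^{T}/\bar r_e$ acts on $E$. Given $\eta\in E$, put $\vartheta_e:=\langle b_e,A^{-1}\eta\rangle/\bar r_e$, so that $\eta=\sum_e\vartheta_eb_e$. By~\eqref{eq:BL} and~\eqref{eq:thomson},
\[
\Var\langle\eta,X\rangle\le\sum_e\vartheta_e^2\bar r_e=\langle\eta,A^{-1}\eta\rangle.\qedhere
\]
\end{proof}

\section{Riesz gas preliminaries}\label{sec:prelim}

\subsection{Displacement coordinates}\label{sec:coord}

Choose one of the $N$ particles uniformly at random and call its position $x_0\in[0,N)$. List the periodic configuration in increasing order as $(x_j)_{j\in\Z}$, so that $x_{j+N}=x_j+N$. There is a unique way to write $x_j=z+j+u_j$ with $z\in\R$ and $u$ in the simplex
\[
K:=\Bigl\{u\in\R^{\Z/N\Z}:\ \sum_ju_j=0,\quad u_{j+1}-u_j>-1\text{ for all }j\Bigr\}.
\]
The law of $u$ is invariant under the cyclic shift $(\tau u)_j:=u_{j+1}$. By translation invariance, $z$ is uniform modulo $N$ and its residue is independent of $u$. Hence $\cX$ has the law of $\{z+j+u_j:j\in\Z\}$ with $z$ uniform on $[0,1)$ and independent of $u$.

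Set
\[
Y_{j,n}:=x_{j+n}-x_j,\qquad Y_n:=Y_{0,n},\qquad Z_n:=Y_n-n=u_n-u_0.
\]
Shift invariance gives $\E u_j=0$ and $\E Y_n=n$. The energy
\begin{equation}\label{eq:V}
V=\frac12\sum_{j=1}^N\sum_{n=1}^{N-1}W(Y_{j,n})=\sum_{j=1}^N\sum_{1\le n<N/2}W(Y_{j,n})
\end{equation}
is a convex function of $u\in K$. In Setting~\ref{set:cl}, the law of $u$ is therefore the log-concave measure $\mu_N$ with density proportional to $e^{-\beta V}$ on $K$.

For the rest of this section, $w$ is the Riesz potential, so that $W''(r)=a\sum_{m\in\Z}|r+mN|^{-2-s}$. Let $H_K:=-\frac{\hbar^2}2\Delta+V$ on $K$, with Dirichlet boundary conditions. Its ground state $\psi_K$ is unique and positive, hence invariant under $\tau$. Define $\mu_N$ to be the probability measure on $K$ with density proportional to $e^{-\beta H_K}(u,u)$ in Setting~\ref{set:th}, and to $\psi_K(u)^2$ in Setting~\ref{set:gs}.

\begin{lem}\label{lem:reduce}
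In Setting~\ref{set:gs}, the ground state of $H$ is unique and $u$ has law $\mu_N$. In Setting~\ref{set:th}, the law of $u$ has density $1+O(e^{-cN})$ with respect to $\mu_N$, uniformly on $K$.
\end{lem}

\begin{proof}
Unordered configurations of distinct points form the quotient of $\R\times K$ by the relabeling $(z,u)\mapsto(z+1,\tau u)$. This relabeling is an even permutation because $N$ is odd. Antisymmetric functions in the form domain vanish when two particles meet. Hence $H$ is unitarily equivalent to $-\frac{\hbar^2}{2N}\partial_z^2+H_K$, acting on functions invariant under the relabeling. Its unique ground state is $\psi_K(u)$.

By the method of images, the diagonal of $e^{-\beta H}$ is proportional to
\[
\sum_{m\in\Z}\exp\Bigl(-\frac{Nm^2}{2\beta\hbar^2}\Bigr)e^{-\beta H_K}(u,\tau^mu).
\]
The Cauchy--Schwarz inequality and shift invariance give $0\le e^{-\beta H_K}(u,\tau^mu)\le e^{-\beta H_K}(u,u)$. The terms with $m\ne0$ therefore contribute a relative error $O(e^{-cN})$.
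\end{proof}

Thus, in Setting~\ref{set:th}, expectations of non-negative functions of $u$ under the two laws agree up to a factor tending to one. We use this without further comment.

\subsection{An upper bound on the Fourier modes of the displacement}

In this subsection, expectations refer to $\mu_N$. Let $B_N$ be the set of $k\in\frac{2\pi}N\Z$ with $0<|k|<\pi$. For $k\in B_N$, define
\[
D_N(k):=\frac1N\E\Bigl|\sum_{j=1}^Ne^{ikj}u_j\Bigr|^2,\qquad\omega_N(k)^2:=2a\sum_{1\le n<N/2}\frac{1-\cos nk}{\E Y_n^{2+s}}.
\]

\begin{prop}\label{prop:upper}
In all three settings, $\mu_N$ is log-concave and $D_N(k)\le\Phi(\omega_N(k))$ for $k\in B_N$.
\end{prop}

\begin{proof}
By~\eqref{eq:V} and the inequality $W''(r)\ge ar^{-2-s}$,
\begin{equation}\label{eq:HessV}
\langle\chi,(\Hess V)\chi\rangle\ge\sum_{j=1}^N\sum_{1\le n<N/2}\frac{a\,(\chi_{j+n}-\chi_j)^2}{Y_{j,n}^{2+s}}.
\end{equation}
If each denominator is replaced by its mean, the form becomes shift invariant, with eigenvalue $\omega_N(k)^2$ on the mode $e^{ikj}$. In Setting~\ref{set:cl} the claim now follows from Lemma~\ref{lem:mean}.

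In Setting~\ref{set:th}, let $M\ge3$ be an integer and $\delta:=\beta/M$. Consider the log-concave density on $K^M$ proportional to
\begin{equation}\label{eq:slices}
\exp\Bigl(-\sum_{t\in\Z/M\Z}\Bigl[\frac{|u^{t+1}-u^t|^2}{2\hbar^2\delta}+\delta V(u^t)\Bigr]\Bigr).
\end{equation}
The marginal density of $u^0$ at $u$ is proportional to the expectation of
\[
\prod_{t=0}^{M-1}\mathbf 1_K(b_{t\delta})\,e^{-\delta V(b_{t\delta})},
\]
where $b$ is a Brownian bridge from $u$ to $u$ in the span of $K$, with duration $\beta$ and variance parameter $\hbar^2$. This product is bounded uniformly in $M$, since $V$ is bounded below. Almost surely, the bridge either stays in $K$ or spends an interval of time outside $\overline K$. By dominated convergence and the Feynman--Kac formula, the marginal converges to $\mu_N$ in total variation as $M\to\infty$. In particular, $\mu_N$ is log-concave. All moments converge as well, because $K$ is bounded.

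Apply Lemma~\ref{lem:mean} to~\eqref{eq:slices}. The edges in the time direction have the constant resistance $\hbar^2\delta$, and those within a time slice are given by $\delta$ times~\eqref{eq:HessV}. The resulting Gaussian is diagonalized by the Fourier transform in $j$ and $t$. Hence the variance of the $k$th normalized mode of $u^0$ is at most
\[
\frac1\beta\sum_{-M/2<l\le M/2}\Bigl[\frac{4M^2\sin^2(\pi l/M)}{\beta^2\hbar^2}+\omega_{N,M}(k)^2\Bigr]^{-1},
\]
where $\omega_{N,M}$ is defined like $\omega_N$, using the law of $u^0$. By dominated convergence, this tends to
\[
\frac1\beta\sum_{l\in\Z}\Bigl[\Bigl(\frac{2\pi l}{\beta\hbar}\Bigr)^2+\omega_N(k)^2\Bigr]^{-1}=\Phi(\omega_N(k)).
\]

Setting~\ref{set:gs} follows by letting $\beta\to\infty$ with $N$ fixed, since $e^{-\beta H_K}/\Tr e^{-\beta H_K}$ converges in trace norm to the projection on $\psi_K$.
\end{proof}

The variable $Y_n$ is positive and log-concave, with mean $n$. Proposition~\ref{prop:1d}(c) therefore gives
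\begin{equation}\label{eq:moment}
\E Y_n^{2+s}\le\Gamma(3+s)\,n^{2+s}.
\end{equation}
Since $\pi/|k|\le N/2$ for $k\in B_N$, it follows that $\omega_N(k)^2\ge ck^2\sum_{1\le n<\pi/|k|}n^{-s}\ge c\,\omega(k)^2$. Consequently
\begin{equation}\label{eq:D}
D_N(k)\le C\,\Phi(\omega(k))\le\frac C{1-\cos k}.
\end{equation}
By Parseval's identity,
\begin{equation}\label{eq:Zvar}
\E Z_n^2=\frac2N\sum_{k\in B_N}(1-\cos nk)D_N(k).
\end{equation}
For $0\le n\le N$ we have $\sum_{k\in B_N}\frac{1-\cos nk}{1-\cos k}=n(N-n)$, so~\eqref{eq:D} gives $\E Z_n^2\le Cn$. By periodicity, shift invariance and Proposition~\ref{prop:1d}(b),
\begin{equation}\label{eq:Zmom}
\E|Z_n|^p\le C_p|n|^{p/2}\qquad\text{for all }n\in\Z,\ p\ge1.
\end{equation}

\subsection{A lower bound on the structure factor}

In this subsection $s\ge0$, and expectations refer to the state of the gas itself. Let $V_0$ be the energy of equally spaced particles.

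\begin{lem}\label{lem:energy}
We have $\sum_{n\ge1}\E[Y_n^{-s};\,Y_n\le\frac12]\le C$. In Settings~\ref{set:th} and~\ref{set:gs}, the mean kinetic energy is at most $CN$.
\end{lem}

\begin{proof}
Since $\sum_j(Y_{j,n}-n)=0$ for each $n$,
\begin{equation}\label{eq:bregman}
V-V_0=\frac12\sum_{j=1}^N\sum_{n=1}^{N-1}G_n(Y_{j,n}),\qquad G_n(y):=W(y)-W(n)-W'(n)(y-n)\ge0.
\end{equation}
If $|x_j-j|\le\frac14$ for all $j$, then $G_n(Y_{j,n})\le C\min(n,N-n)^{-2-s}$, so $V-V_0\le CN$.

We claim that the mean total energy is at most $V_0+CN$. For the ground state, use as a trial function the Slater determinant of the integer translates of a bump supported in $[-\frac14,\frac14]$. For $\beta<\infty$, let $\Xi(\beta)$ be $\frac1{N!}\int e^{-\beta(V-V_0)}$ in Setting~\ref{set:cl} and $\Tr e^{-\beta(H-V_0)}$ in Setting~\ref{set:th}. The same configurations, or the same trial function, give $\Xi(\beta)\ge e^{-CN}$. Dropping the non-negative term $V-V_0$ gives $\Xi(\beta/2)\le(CN)^N/N!\le e^{CN}$. By the convexity of $\log\Xi$, the mean energy exceeds $V_0$ by at most $\frac2\beta\log(\Xi(\beta/2)/\Xi(\beta))\le CN$. This proves the claim.

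As $V\ge V_0$, both the kinetic energy and $\E(V-V_0)$ are at most $CN$. Finally, for $y\le\frac12$ and $1\le n<N$,
\[
G_n(y)=\int_y^n(r-y)W''(r)\,dr\ge a\int_y^{2y}(r-y)r^{-2-s}dr=cy^{-s}.
\]
Insert this in~\eqref{eq:bregman}, and note that $Y_n\ge N$ for $n\ge N$.
\end{proof}

For non-zero $k\in\frac{2\pi}N\Z$, let $S_N(k):=\frac1N\E|\sum_{j=1}^Ne^{ikx_j}|^2$. Put $\Phi_0(\omega):=1/(\beta\omega^2)$ if $\beta<\infty$, and $\Phi_0(\omega):=\hbar/(2\omega)$ if $\beta=\infty$.

\begin{prop}\label{prop:lower}
For every $\eps>0$ there is $C_\eps$ such that, for $k\in\frac{2\pi}N\Z$ with $0<|k|\le\frac12$,
\[
S_N(k)\ge k^2\Phi_0(\Lambda_\eps(k)),\qquad\Lambda_\eps(k)^2:=C_\eps k^2+a(1+\eps)\int_{1/2}^\infty\frac{\min(k^2r^2,4)}{r^{2+s}}\,dr.
\]
\end{prop}

\begin{proof}
For $|t|\le1$, apply the circle diffeomorphism $T_t(x):=x+t\sin kx$ to every particle. In the quantum settings this means applying the unitary operator defined by
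\[
(U_t\psi)(T_tx_1,\dots,T_tx_N):=\psi(x)\prod_jT_t'(x_j)^{-1/2}.
\]
Let $\mathcal E(t)$ be the resulting change in the mean energy. Below, $t\to0$ with $N$ and $k$ fixed, and a bar denotes the average of a function over the circle.

\smallskip\noindent\emph{Step 1: the potential energy.}
The map $T_t$ changes each distance $r$ on the circle by a factor of at most two. Hence the first two $t$-derivatives of the corresponding pair energy are $O(1+r^{-s})$. By Lemma~\ref{lem:energy} we may differentiate under the expectation. Averaging over translations of the configuration removes the first-order term and replaces $(\sin kx_i-\sin kx_j)^2$ by $1-\cos k(x_i-x_j)$. The potential energy therefore changes by $\frac14Nt^2\Omega^2+o(t^2)$, where
\[
\Omega^2:=\sum_{n=1}^{N-1}\E\bigl[W''(Y_n)(1-\cos kY_n)\bigr]=2a\sum_{n\ge1}\E\,\frac{1-\cos kY_n}{Y_n^{2+s}}.
\]
The second equality uses $Y_{n+mN}=Y_n+mN$ and $kN\in2\pi\Z$.

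Thus $\Omega^2\le a\sum_{n\ge1}\E g(Y_n)$, where $g(r):=\min(k^2r^2,4)r^{-2-s}$ is non-increasing. By Lemma~\ref{lem:energy}, the terms with $Y_n\le\frac12$ contribute at most $Ck^2$. By~\eqref{eq:Zmom} with $p=4$,
\[
\sum_{n\ge1}\P(Y_n\le r)\le(1+\eps)r+\sum_{n\ge1}\P\Bigl(Y_n\le\frac n{1+\eps}\Bigr)\le(1+\eps)r+C_\eps.
\]
Integrating this against $-g'(r)\,dr$ over $(\frac12,\infty)$ bounds the remaining terms. We obtain $\Omega^2\le\Lambda_\eps(k)^2$.

\smallskip\noindent\emph{Step 2: the kinetic energy.}
The quantum states are mixtures of joint eigenfunctions $\psi$ of $H$ and the total momentum. For such a normalized $\psi$, a change of variables followed by averaging over translations gives
\[
\|\partial_jU_t\psi\|^2=\int\frac1{T_t'(x_j)^2}\Bigl|\partial_j\psi-\frac{T_t''(x_j)}{2T_t'(x_j)}\psi\Bigr|^2
=\overline{(T_t')^{-2}}\,\|\partial_j\psi\|^2+\tfrac14\overline{(T_t'')^2(T_t')^{-4}}.
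\]
The cross term vanishes because $T_t''(T_t')^{-3}$ is the derivative of a periodic function. The two averages are $1+O(t^2k^2)$ and $O(t^2k^4)$. By Lemma~\ref{lem:energy}, the kinetic energy grows by at most $CNt^2k^2$. After enlarging $C_\eps$ and writing $\Lambda:=\Lambda_\eps(k)$, we have in all settings
\begin{equation}\label{eq:cost}
\mathcal E(t)\le\tfrac14Nt^2\Lambda^2+o(t^2).
\end{equation}

\smallskip\noindent\emph{Step 3: positive temperature.}
Let $F:=\sum_j\cos kx_j$. Translation invariance gives $\E F=0$ and $\E F^2=\frac12NS_N(k)$. The mean of $F$ in the deformed state is $\E_tF=-\frac12Nkt+O(t^2)$.

The relative entropy $I(t)$ of the deformed state with respect to the Gibbs state equals $\beta\mathcal E(t)$ in Setting~\ref{set:th}. In Setting~\ref{set:cl} it equals $\beta\mathcal E(t)-N\,\overline{\log T_t'}$, and $\overline{\log T_t'}=O(t^2k^2)$. Enlarging $C_\eps$ once more, we have $I(t)\le\frac14\beta Nt^2\Lambda^2+o(t^2)$ in both cases.

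The Gibbs variational principle, combined with the Golden--Thompson inequality in the quantum case, gives $\lambda\E_tF\le I(t)+\log\E e^{\lambda F}$ for all real $\lambda$. Take $\lambda=-\ell t$, divide by $Nt^2/4$ and let $t\to0$. This yields
\[
2\ell k\le\beta\Lambda^2+\ell^2S_N(k)\qquad\text{for all }\ell\in\R,
\]
and hence $S_N(k)\ge k^2/(\beta\Lambda^2)$.

\smallskip\noindent\emph{Step 4: the ground state.}
Let $\psi$ be the normalized ground state and let $A:=H-\inf\operatorname{spec}H$. Since $\psi\in H^1$, the quotient $(U_t\psi-\psi)/t$ converges in $L^2$ to
\[
\dot\psi:=-\sum_j\Bigl(\sin(kx_j)\,\partial_j\psi+\frac k2\cos(kx_j)\,\psi\Bigr).
\]
We have $\|A^{1/2}(U_t\psi-\psi)\|^2=\mathcal E(t)$. The lower semicontinuity of the form and~\eqref{eq:cost} give $\|A^{1/2}\dot\psi\|^2\le\frac14N\Lambda^2$. Moreover, $F\psi$ lies in the domain of $A$, with
\[
A(F\psi)=-\hbar^2\bigl(\nabla F\cdot\nabla\psi+\tfrac12(\Delta F)\psi\bigr)=-\hbar^2k\,\dot\psi.
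\]
The spectral moments $m_p:=\|A^{p/2}F\psi\|^2$ therefore satisfy
\[
m_0=\tfrac12NS_N(k),\qquad m_1=\tfrac{\hbar^2}2\E|\nabla F|^2=\tfrac14N\hbar^2k^2,\qquad m_3\le\tfrac14N\hbar^4k^2\Lambda^2.
\]
H\"older's inequality $m_1^3\le m_0^2m_3$ gives $S_N(k)\ge\hbar k^2/(2\Lambda)$.
\end{proof}

\section{Proofs of the results on Riesz gases}\label{sec:proofs}

Fix a thermodynamic limit $P$ and a sequence of values of $N$ along which it is attained. We pass to further subsequences freely.

\subsection{Crystallization}

The following criterion is a version of the argument in~\cite{AM80,AGL01}.

\begin{lem}\label{lem:criterion}
Suppose that $\E\bar u_m^2\le\eps_m$ whenever $1\le m<N$, where the $\eps_m$ are finite, independent of $N$, and tend to zero. Then $P$ is a crystal, and $P_\theta$ is the law of $\{\theta+j+u_j:j\in\Z\}$ for a subsequential limit $(u_j)$ of the displacements. The number of particles in a bounded interval is almost surely determined by the configuration outside it.
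\end{lem}

\begin{proof}
Since $\E u_j^2\le\eps_1$, along a subsequence the displacements converge in law to a stationary centered sequence $(u_j)_{j\in\Z}$ with $\E\bar u_m^2\le\eps_m$. By Chebyshev's inequality, the probability that some particle with label $|j|>M$ lies in a given bounded interval is $O(1/M)$, uniformly in $N$. Hence $P$ is the law of the points $x_j=z+j+u_j$, with $z$ uniform on $[0,1)$ and independent of $u$.

By the ergodic theorem, the averages of $(u_j)$ in either direction converge almost surely. Their limits vanish because $\eps_m\to0$. Let $y_1\le y_2\le\cdots$ be the particles to the right of a point $b$. Then $y_i=x_{j_++i}$ for some integer $j_+$, and
\begin{equation}\label{eq:phase}
\lim_{n\to\infty}\frac1n\sum_{i=1}^n(y_i-i)=z+j_+.
\end{equation}
Define $\Theta(\cX)$ to be the left-hand side modulo one. It does not depend on $b$, so it is unaffected by changes in bounded sets. It increases by $t$ when $\cX$ is translated by $t$, and it equals $z$. This proves the first assertion.

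Finally, let $I$ be a bounded interval, and list the particles to its right and left as $y_i=x_{j_++i}$ and $y_{-i}=x_{j_--i}$, $i\ge1$. The averages of $y_{-i}+i$ converge to $z+j_-$. Together with~\eqref{eq:phase}, this determines $j_+-j_-+1$, which is the number of particles in $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The vector $X_j:=j+u_j$, $1\le j\le N$, is log-concave on an affine hyperplane. Since $W-w$ is convex on $(0,N)$, it satisfies~\eqref{eq:hess} with $\beta J$ in place of $J$. The gaps $x_{j+1}-x_j$ form a non-negative stationary sequence with mean one. The maximal ergodic inequality therefore gives
\[
\P(X_j-X_1\le2j\text{ for all }j)\ge\tfrac12.
\]
As $\bar u_N=0$, Theorem~\ref{thm:block} with $n=N$ and $\lambda=2$ yields
\[
\E\bar u_m^2\le\frac C\beta\int_{2m}^\infty\frac{dr}{r^3J(r)}.
\]
By~\eqref{eq:dyson}, Lemma~\ref{lem:criterion} applies.
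\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $\kappa:=1+s$ if $\beta<\infty$ and $\kappa:=(1+s)/2$ if $\beta=\infty$. The assumption $-1<s<s_c$ says exactly that $0<\kappa<1$. By~\eqref{eq:omega} and~\eqref{eq:D}, we have $D_N(k)\le C|k|^{-\kappa}$. Parseval's identity then gives
\[
\E\bar u_m^2\le\frac CN\sum_{k\in B_N}\min\bigl(1,(mk)^{-2}\bigr)|k|^{-\kappa}\le Cm^{\kappa-1},
\]
so Lemma~\ref{lem:criterion} applies.

Under $\mu_N$ we have $\E u_0^2=\frac1N\sum_{k\in B_N}D_N(k)$. The terms with $|k|\le\delta$ contribute $O(\delta^{1-\kappa})$. For the other terms, use Proposition~\ref{prop:upper} together with
\[
\omega_N(k)^2\ge\frac{\omega(k)^2-CN^{-1-s}}{\Gamma(3+s)},
\]
which follows from~\eqref{eq:moment}. Letting $N\to\infty$ and then $\delta\to0$ proves~\eqref{eq:DW}.

The intensity measure of $P_\theta$ is the periodization of the law of $\theta+u_0$. If its density is constant, then $u_0$ is uniform modulo one, and $\E u_0^2\ge\E\operatorname{dist}(u_0,\Z)^2=\frac1{12}$. This is impossible when $v<\frac1{12}$.
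\end{proof}

\subsection{The number variance}\label{sec:number}

Now let $s>-1$ be arbitrary. By~\eqref{eq:Zmom}, we may assume that $(Y_n)_{n\in\Z}$ converges in law, together with all moments. From now on, $Y_n$ and $Z_n$ denote the limits, and $\sigma_n^2:=\E Z_n^2$. The limit has stationary gaps and log-concave finite-dimensional distributions, and it satisfies~\eqref{eq:moment} and~\eqref{eq:Zmom}. The gaps are almost surely positive, since a log-concave law with mean one has no atom at zero. Also $Y_n\to\pm\infty$ as $n\to\pm\infty$.

For finite $N$, the set $\{Y_n\}$ is the configuration seen from a typical particle. Thus, for bounded continuous $G$,
\begin{equation}\label{eq:palm}
\E G(\cX)=\E\int_0^{Y_1}G(\{Y_n-t:n\in\Z\})\,dt,\qquad\E\cN(L)^2=L+2\sum_{n\ge1}\E(L-Y_n)_+.
\end{equation}
The first identity passes to the limit. It shows that $P$ has intensity one and that $\{Y_n\}$ is its Palm version, so the second identity holds for $P$ too. By~\eqref{eq:Zmom}, the $n$th summand is $O_L(n^{-2})$, uniformly in $N$. Hence $\Var\cN(L)$ converges to its value under $P$.

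The next lemma is a rigorous form of a relation familiar from random matrix theory~\cite{FMP78}.

\begin{lem}\label{lem:compare}
For all sufficiently large integers $L$, we have $|\Var\cN(L)-\sigma_L^2|\le C(1+\sigma_L^{9/5})$.
\end{lem}

\begin{proof}
For $m\in\Z$, let $h_m(\zeta):=|\zeta+m|-|m|-\sgn(m)\zeta$. Subtract the identity $L^2=L+2\sum_{n\ge1}(L-n)_+$ from the second identity in~\eqref{eq:palm}. Since $\E Z_n=0$, we get
\[
\Var\cN(L)=\sum_{m>-L}\E h_m(Z_{L+m}).
\]
The function $\sum_{m\in\Z}h_m(\zeta)=|\zeta|+2\sum_{m\ge1}(|\zeta|-m)_+$ is the linear interpolation of $\zeta^2$ between integers. Therefore $\sum_{m\in\Z}\E h_m(Z_L)$ differs from $\sigma_L^2$ by at most $\frac14$.

We compare the two sums term by term. Let $M:=1+\lfloor\sigma_L^{6/5}\rfloor$, which is less than $L$ for large $L$ by~\eqref{eq:Zmom}. Each $h_m$ is $2$-Lipschitz, so for $|m|\le M$ the two terms differ by at most $2\E|Z_{L+m}-Z_L|\le C\sqrt M$. For $|m|>M$, we use $0\le h_m(\zeta)\le2\zeta^6/|m|^5$. By Proposition~\ref{prop:1d}(b) and~\eqref{eq:Zmom}, both $\E Z_L^6$ and $\E Z_{L+m}^6$ are at most $C(\sigma_L^6+|m|^3)$. The total difference is thus at most
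\[
C\bigl(M^{3/2}+\sigma_L^6M^{-4}+1\bigr)\le C(1+\sigma_L^{9/5}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:number}]
It suffices to treat integer $L$, since $\cN(1)$ has a finite second moment. Using the limiting moments, define
\[
\omega_*(k)^2:=2a\sum_{n\ge1}\frac{1-\cos nk}{\E Y_n^{2+s}}\ge\frac{\omega(k)^2}{\Gamma(3+s)}.
\]
Insert Proposition~\ref{prop:upper} into~\eqref{eq:Zvar}, keeping only the first $m$ terms in the definition of $\omega_N^2$. For fixed $L$, the summands are then bounded uniformly in $k$, $N$ and $m$. Letting $N\to\infty$ and then $m\to\infty$ gives
\begin{equation}\label{eq:up}
\sigma_L^2\le\frac2\pi\int_0^\pi(1-\cos kL)\,\Phi(\omega_*(k))\,dk.
\end{equation}
If $s<s_c$, the right-hand side is bounded in $L$, and Lemma~\ref{lem:compare} shows that $\Var\cN(L)$ is bounded.

Let $s\ge s_c$. For finite $N>L$, translation invariance and Parseval's identity give
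\[
\Var\cN(L)=\frac2N\sum_{k\in\frac{2\pi}N\Z\setminus\{0\}}\frac{1-\cos kL}{k^2}\,S_N(k).
\]
By Proposition~\ref{prop:lower}, the limit satisfies
\begin{equation}\label{eq:low}
\Var\cN(L)\ge\frac2\pi\int_0^{1/2}(1-\cos kL)\,\Phi_0(\Lambda_\eps(k))\,dk.
\end{equation}
By~\eqref{eq:omega} we have $\Lambda_1\le C\omega$ on $(0,\frac12]$, and $\Phi_0\asymp\Phi$ on bounded sets. So~\eqref{eq:up}, \eqref{eq:low} and Lemma~\ref{lem:compare} show that
\[
\Var\cN(L)\asymp\int_0^{1/2}(1-\cos kL)\,\Phi_0(\omega(k))\,dk\qquad\text{as }L\to\infty.
\]
Substituting~\eqref{eq:omega} gives the table.

Finally, let $s=1$ and $\beta=\infty$, so that $a=2$. By~\eqref{eq:Zmom}, $\E Y_n^3/n^3\to1$. Hence, as $k\searrow0$,
\[
\omega_*(k)^2\sim2k^2\log(1/k),\qquad\Lambda_\eps(k)^2\sim2(1+\eps)k^2\log(1/k).
\]
Splitting at $k=1/L$ and integrating the oscillating part by parts gives
\[
\int_0^{1/2}\frac{1-\cos kL}{k\sqrt{\log(1/k)}}\,dk=2\sqrt{\log L}+O(1).
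\]
Thus the right-hand side of~\eqref{eq:up} is asymptotic to $\frac{\sqrt2\,\hbar}\pi\sqrt{\log L}$. The right-hand side of~\eqref{eq:low} is asymptotic to $(1+\eps)^{-1/2}$ times the same quantity. Since $\eps$ is arbitrary, Lemma~\ref{lem:compare} yields~\eqref{eq:schulz}.
\end{proof}

\subsection{Absence of periodic order}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
We keep the notation of Section~\ref{sec:number}, and let $\tau$ be the shift of the gap sequence. By Theorem~\ref{thm:number} and Lemma~\ref{lem:compare}, $\sigma_n\to\infty$.

Call an event a \emph{box} if it requires finitely many gaps to lie in prescribed intervals. Let $A$ be a box. The measure $\P(Y_n\in\cdot\,,\,A)$ is either zero or log-concave. Its density is at most that of $Y_n$, hence at most $C/\sigma_n$ by Proposition~\ref{prop:1d}(a). A log-concave function is unimodal, so this density has total variation at most $2C/\sigma_n$. Integration by parts gives
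\begin{equation}\label{eq:box}
\bigl|\E[e^{iqY_n}\mathbf 1_A]\bigr|\le\frac{2C}{|q|\sigma_n}\qquad\text{for every box $A$ and every }q\ne0.
\end{equation}

Suppose that $\Psi(\cX+t)=e^{iqt}\Psi(\cX)$, with $q\ne0$ and $\Psi\ne0$. As for any measurable flow, we may choose a version of $\Psi$ for which this holds for all $t$ on an invariant set of full measure. Dividing by $|\Psi|$ where it is non-zero, we may assume that $\Psi$ is bounded. By~\eqref{eq:palm}, $\Psi_0:=\Psi(\{Y_n\})$ is a non-zero bounded function of the gaps, and $\Psi_0\circ\tau^n=e^{-iqY_n}\Psi_0$. Hence
\begin{equation}\label{eq:eigen}
\E|\Psi_0|^2=\E\bigl[e^{iqY_n}(\Psi_0\circ\tau^n)\overline{\Psi_0}\,\bigr]\qquad\text{for all }n.
\end{equation}

Linear combinations of indicators of boxes are dense in $L^2$. If $G$ is such a combination, then so is $(G\circ\tau^n)\overline G$, with coefficients and number of terms independent of $n$. By~\eqref{eq:box}, $\E[e^{iqY_n}(G\circ\tau^n)\overline G]\to0$. Approximating $\Psi_0$ by such functions shows that the right-hand side of~\eqref{eq:eigen} tends to zero. Thus $\Psi_0=0$ almost surely, a contradiction.
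\end{proof}

\end{document}
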